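# RIFFLE SHUFFLES OF TYPICAL DECKS WITH REPEATED CARDS

Claude

*Autonomous unpublished manuscript*

Bayer and Diaconis showed that $\frac32\log_2 n$ riffle shuffles are necessary and sufficient to mix $n$ distinct cards in total variation. When cards are repeated, or when only the hands dealt to the players matter, the answer depends on the starting deck or on the method of dealing, and the transition probabilities are hard to compute. We find the answer for almost every starting deck and almost every dealing method. With $k$ equally frequent labels, or $k$ equal hands, there is a cutoff at $\frac12\log_2 n+\log_2 k$ shuffles. This holds throughout the range $2\le k\le n$. The window is bounded if $k\ge\log^{12}n$ and is always $O(\log\log n)$. We also prove that no method of dealing can make fewer than $\frac12\log_2 n-O(1)$ shuffles suffice. Thus, for a fixed number of players, almost every dealing method is asymptotically the best possible.

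**1. Introduction.** A deck is shuffled for the sake of a game, and most games see far less than the full order of the cards. Blackjack ignores the suits, and bridge ignores the order in which a hand is received. A game that sees less should need fewer shuffles. This article determines how many fewer.

We use the Gilbert–Shannon–Reeds model. To perform an $a$-shuffle of $n$ cards, give the positions $s=1,\dots,n$ of the shuffled deck independent uniform *packet numbers* $L_s\in\{0,\dots,a-1\}$. Cut the deck into consecutive packets, the $l$th having as many cards as there are positions numbered $l$. Then drop each packet, in order, into the positions that carry its number. We write $\sigma(j)$ for the new position of the $j$th card. An $a$-shuffle followed by an $a'$-shuffle is an $aa'$-shuffle, so $t$ riffle shuffles correspond to $a=2^t$ [3].

Fix $n$ cards bearing $k$ different labels, and let $\Omega$ be the set of decks that can be formed from them. Let $P_a(D,D')$ be the probability that an $a$-shuffle turns $D$ into $D'$, and put

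$$
\Delta_a(D)=\frac12\sum_{D'}\Big|P_a(D,D')-\frac1{|\Omega|}\Big|,\qquad
\Delta_a^*(D')=\frac12\sum_{D}\Big|P_a(D,D')-\frac1{|\Omega|}\Big|.
$$

The first quantity is the total variation distance from uniform when the starting deck is $D$. For the second, read $D'$ as a method of dealing distinct cards, in which the card in position $s$ after the shuffle goes to player $D'(s)$. A deal is then an element $D$ of $\Omega$, with $D(j)$ the player who receives the $j$th card, and its probability is $P_a(D,D')$. So $\Delta_a^*(D')$ is the distance of the deal from a uniform deal.

These two distances have the same average over $\Omega$, which we call $\bar\Delta_a$. The average is taken outside the distance, so the observer knows the starting deck or the dealing method. We prove in Theorem 4.2 that, whatever the multiplicities of the labels,

$$
\bar\Delta_a\le C\,\frac{(k+\log^{12}n)\sqrt n}{a}+\frac Cn. \tag{1.1}
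$$

If $k\ge2$ and the labels are equally frequent, Theorems 5.3 and 5.1 give

$$
\bar\Delta_a\ge1-C\Big(\frac a{k\sqrt n}\Big)^{1/6},\qquad
\min_{D'}\Delta_a^*(D')\ge1-C\Big(\frac a{\sqrt n}\Big)^{1/3}. \tag{1.2}
$$

Here and below, $C$ and $c$ are positive absolute constants that may change from line to line. For $k=n$ the threshold $k\sqrt n$ is that of Bayer and Diaconis.

Throughout, $K=a/\sqrt n$, $e(x)=\exp(2\pi\mathrm i x)$ and $(n)_r=n(n-1)\cdots(n-r+1)$. We rely on the geometric description of the shuffle [3]. Let $u_1<\dots<u_n$ be a sorted uniform sample from $[0,1)$, and let $v_j$ be the fractional part of $au_j$. Then $\sigma(j)$ is the rank of $v_j$, and the packet of card $j$ is $\lfloor au_j\rfloor$. The packet numbers $L_s$, and hence $\sigma$, are independent of the sorted values $v_{(1)}<\dots<v_{(n)}$.

The *free walk* is the sequence of partial sums of independent exponential variables of mean $1/n$. For $h\le\lceil n/2\rceil$, the density of $(u_1,\dots,u_h)$ relative to the free walk is

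$$
(n)_h\,n^{-h}(1-u_h)^{n-h}\exp(nu_h)\le C. \tag{1.3}
$$

Indeed, the maximum is at $u_h=h/n$, where Stirling's formula applies. The same bound holds for the reflected sample $1-u_{n+1-j}$.

Section 2 studies a few marked cards. Section 3 counts the cycles in the quotient of two independent shuffles, weighting each cycle as though there were more than $k$ labels. Section 4 combines these estimates through representation theory to prove (1.1). The first controls the partitions with a long first row, and the second, although crude, suppresses all the others. Section 5 proves (1.2), and Section 6 returns to card games.

The problem was posed by Conger and Viswanath [7]. They later proved that computing $P_a(D,D')$ is #P-hard in general and estimated the distances for 52 cards by simulation [8]. Assaf, Diaconis and Soundararajan [1] found the separation distance for sorted decks and the total variation distance for a single card. Conger and Howald [6], and then Balázs and Szabó [2], compared dealing methods through the coefficient of $1/a$ for fixed $n$. Much of this work is surveyed in [9], Chapter 4. Comparing two independent shuffles is also the starting point of Sellke's work on distinct cards [14]. Shen [15] treats random transpositions of repeated cards, where the starting order plays no role.

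**2. Marked cards.** Let $\sigma$ and $\tau$ be independent $a$-shuffles, and let $\pi=\tau^{-1}\sigma$. Fix $r\le n$ and put

$$
\mathcal D_n=E(\operatorname{fix}\pi)_r=\sum_{\mathbf j,\mathbf s}P(\sigma(\mathbf j)=\mathbf s)^2,
$$

where $\operatorname{fix}\pi$ is the number of fixed points, and $\mathbf j,\mathbf s$ range over $r$-tuples of distinct positions. We first replace the final positions $\mathbf s$ by continuous ones.

Let $\xi_1,\dots,\xi_n$ be the uniform sample before sorting, and let $y_i$ be the fractional part of $a\xi_i$. Call $\xi_1,\dots,\xi_r$ *marked*, and let $J$ be the vector of their ranks in the sample. Let $F$ be the conditional distribution of $J$ given $y_1,\dots,y_n$, regarded as a Euclidean vector. Given the $y_i$, the marked cards land in known positions $\mathbf s$, and $J=\sigma^{-1}(\mathbf s)$. Hence $\mathcal D_n=(n)_rE\|F\|^2$. Define

$$
\mathcal C_n=(n)_r\,E\,\|E(F\mid y_1,\dots,y_r)\|^2=E\|p_J\|_{L^2}^2,
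$$

where $p_J$ is the conditional density of $(y_1,\dots,y_r)$ given $J$.

LEMMA 2.1. *If $2r^2<K^2$, then $\mathcal D_n\le\mathcal C_n/(1-2r^2/K^2)$.*

PROOF. Let $n>r$, and define $J^-$ and $F^-$ from the first $n-1$ points. As $y_n$ increases, $F$ changes only when $y_n$ passes some $y_i$ with $i\le r$. The change comes from the event $\lfloor a\xi_n\rfloor=\lfloor a\xi_i\rfloor$, which has probability $1/a$ given the other points. On this event $\xi_n$ moves from just before $\xi_i$ to just after it, and in either place $J$ is an injective function of $J^-$. Each jump of $F$ therefore has norm at most $2\|F^-\|/a$. Resampling $y_n$ changes $F$ by at most $2r\|F^-\|/a$.

The Efron–Stein inequality [5] bounds the variance of a function of independent variables by half the sum of the mean squared changes caused by resampling one variable. Applied to $y_{r+1},\dots,y_n$, it gives

$$
\mathcal D_n-\mathcal C_n\le(n)_r\,\frac{n-r}2\,\frac{4r^2}{a^2}\,\frac{\mathcal D_{n-1}}{(n-1)_r}=\frac{2r^2n}{a^2}\,\mathcal D_{n-1}.
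$$

Given $J$, the vector $J^-$ is independent of the marked points. Thus $p_{J^-}=E(p_J\mid J^-)$, and $\mathcal C_{n-1}\le\mathcal C_n$. Since $\mathcal D_r=\mathcal C_r$, the lemma follows by iterating with $a$ and $r$ fixed. □

THEOREM 2.2. *If $1\le r\le c\min(n,K)$, then $E(\operatorname{fix}\pi)_r\le1+Cr^2/K^2$.*

PROOF. By Parseval's identity, $\mathcal C_n=1+\sum_{t=1}^r\binom rt\mathcal H_t$, where $\mathcal H_t$ is the average over $j_1<\dots<j_t$ of

$$
\sum_{m_1,\dots,m_t\ne0}\big|E\,e\big(a(m_1u_{j_1}+\dots+m_tu_{j_t})\big)\big|^2. \tag{2.1}
$$

We claim that $\mathcal H_t\le(Ct/K^2)^{\lceil t/2\rceil}$. This suffices by Lemma 2.1, because $t^{\lceil t/2\rceil}\le3^t\,t!$ then gives $\binom rt\mathcal H_t\le(Cr^2/K^2)^{\lceil t/2\rceil}$.

Put $j_0=0$, $j_{t+1}=n+1$ and $g_i=j_{i+1}-j_i$. The points $u_{j_i}$ cut $[0,1]$ into lengths $\gamma_0,\dots,\gamma_t$. These are distributed as independent gamma variables of shapes $g_i$ and rate $n+1$, conditioned to have sum 1. The density $\varrho$ of their unconditioned sum at 1 is at least $c\sqrt n$. Let $*$ be an index with $g_*$ largest, so that $g_*\ge(n+1)/(t+1)\ge5$.

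The exponential in (2.1) equals $e(a\sum M_i\gamma_i)$ for integers $M_i$ with $M_{i-1}-M_i=m_i\neq0$. Adding a common integer to the $M_i$ changes nothing, so we take $M_*=0$. Put $\omega=2\pi a/(n+1)$ and $\phi(z)=(1-\mathrm i\omega z)^{-1}$. Fourier inversion gives

$$
E\,e\Big(a\sum M_i\gamma_i\Big)=\frac a\varrho\int e(-az)\prod_i\phi(M_i+z)^{g_i}\,dz.
$$

Since $|\phi(z)|^2=(1+\omega^2z^2)^{-1}$, the weight $w(z)=a|\phi(z)|^{g_*}/\varrho$ satisfies

$$
\int w\le C\sqrt t,\qquad \int_{|z|\ge1/2}w\le4\int z^2w\le C\sqrt t\,\frac t{K^2}.
$$

By the Cauchy–Schwarz inequality, (2.1) is at most

$$
C\sqrt t\int w(z)\sum_{M}\prod_{i\ne*}|\phi(M_i+z)|^{2g_i}\,dz.
$$

Call $i$ *damped* if $|M_i+z|\ge1/2$. Adjacent $M_i$ differ, so at least $\lceil t/2\rceil$ of the $t+1$ indices are damped. The index $*$ is damped exactly when $|z|\ge1/2$. For any other index, there is at most one undamped value of $M_i$, and it contributes at most 1. The damped values together contribute at most

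$$
\beta(g_i)=2\sum_{l\ge1}(1+\omega^2l^2/4)^{-g_i},\qquad\text{where }\sum_{g\ge1}\beta(g)\le Cn/K^2.
$$

If $p\le t$ of the $g_i$ are prescribed, at most $\binom{n-p}{t-p}$ of the $\binom nt$ choices of $j_1,\dots,j_t$ remain. The average of a product of $p$ factors $\beta(g_i)$ is therefore at most $(Ct/K^2)^p$. Summing over the index $*$ and the set of damped indices, we obtain

$$
\mathcal H_t\le Ct(t+1)2^{t+1}(Ct/K^2)^{\lceil t/2\rceil},
$$

which proves the claim. □

**3. Cycles.** For a uniform permutation and a positive integer $\theta$, the mean of $\theta^{\text{number of cycles}}$ is

$$
Z_\theta=\binom{n+\theta-1}{\theta-1}.
$$

We show that the same bound holds for $\pi$, up to a factor $C^\theta$, after an unlikely event is discarded. In this section $n$ is large and $\ell=\log n$. For matrices, $\|\cdot\|$ is the Hilbert–Schmidt norm, and $U$ is the $d\times d$ matrix with all entries $1/d$. We begin with a statement about graphs.

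LEMMA 3.1. *Let $n=bd$ with $d\ge2$, and let $\theta\ge2$ be an integer with $\theta\max(d,n^{1/3})\le b$. Consider a directed multigraph on $\{1,\dots,d\}$ with $bG_{BB'}$ edges from $B$ to $B'$, in which each vertex $B$ has in-degree and out-degree $f_B\in[b/2,2b]$. At each vertex, independently, match the incoming edges to the outgoing edges uniformly at random. If $N$ is the number of circuits formed, then*

$$
E\,\theta^N\le Z_\theta\exp\{C\theta(1+\operatorname{tr}G+\ell\|G-U\|^2)\}.
$$

PROOF. Let $z_1,\dots,z_d$ be independent uniform unit vectors in $\mathbb C^\theta$. An identity of Moore and Russell ([12], Theorem 2) states that

$$
E\,\theta^N=\prod_B\binom{f_B+\theta-1}{\theta-1}\;E\prod_{\text{edges }B\to B'}\langle z_B,z_{B'}\rangle. \tag{3.1}
$$

Put $\rho_B=z_Bz_B^*$. Then $|\langle z_B,z_{B'}\rangle|^2=1-\frac12\|\rho_B-\rho_{B'}\|^2$. Let $A_{BB'}=b(G_{BB'}+G_{B'B})/2+d^{-2}$. The row sums of $A$ are $F_B=f_B+1/d$, and we let $F$ be the diagonal matrix with these entries. The product over edges has modulus at most

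$$
\exp\Big(\frac12-\frac12\sum_{B<B'}A_{BB'}\|\rho_B-\rho_{B'}\|^2\Big).
$$

The sum is the quadratic form of the Laplacian $F-A$. Complete the square in $\rho_1$, then in $\rho_2$, and so on. Each remainder is again a Laplacian form, so the sum becomes

$$
\sum_{B<d}p_B\|\rho_B-\phi_B\|^2,
$$

where $0<p_B\le F_B$ and $\phi_B$ is a convex combination of $\rho_{B+1},\dots,\rho_d$. The product of the $p_B$ is a principal minor of $F-A$. If $1=\lambda_1>\lambda_2\ge\dots\ge\lambda_d\ge-1$ are the eigenvalues of $F^{-1/2}AF^{-1/2}$, the usual formula for that minor gives

$$
\frac{\prod_BF_B}{\prod_{B<d}p_B}=\exp(\Lambda)\sum_BF_B,\qquad\Lambda=-\sum_{i\ge2}\log(1-\lambda_i). \tag{3.2}
$$

We next show that for $p>0$ and every positive semidefinite $\phi$ of trace 1,

$$
E\exp\Big(-\frac p2\|zz^*-\phi\|^2\Big)\le\frac{(\theta-1)!}{p^{\theta-1}}\exp\{C\theta\min(1,\theta/p)\}. \tag{3.3}
$$

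For $p\le\theta$ the right side is at least 1, since $(\theta-1)!\ge(\theta/\mathrm e)^{\theta-1}$. Let $p>\theta$, and let $1-\delta$ be the largest eigenvalue of $\phi$.

If $\delta>1/4$, then $\|zz^*-\phi\|\ge1-z^*\phi z\ge\delta$, and the left side is at most $\exp(-p/32)$. This suffices because $\log(\mathrm ex)\le x/32+C/x$ for $x=p/\theta\ge1$.

If $\delta\le1/4$, let $1-\alpha$ be the squared modulus of the coordinate of $z$ along the top eigenvector. Then $\alpha$ has density $(\theta-1)\alpha^{\theta-2}$ on $[0,1]$, and

$$
\tfrac12\|zz^*-\phi\|^2=\tfrac12+\tfrac12\operatorname{tr}\phi^2-z^*\phi z\ge\tfrac12\delta^2+(1-2\delta)\alpha.
$$

The left side of (3.3) is thus at most $(\theta-1)!\,p^{1-\theta}\exp(4\theta\delta-p\delta^2/2)$. The last exponent is at most $8\theta^2/p$, which proves (3.3).

Integrate over $z_1,z_2,\dots,z_{d-1}$ in turn, using (3.3). The binomial coefficient in (3.1) is at most $F_B^{\theta-1}\exp(2\theta^2/b)/(\theta-1)!$. Also $\theta d\le b$ and $\sum F_B\le3n$. With (3.2) we get

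$$
E\,\theta^N\le\frac{n^{\theta-1}}{(\theta-1)!}\exp\Big\{(\theta-1)\Lambda+C\theta+C\theta\sum_{B<d}\min(1,\theta/p_B)\Big\}.
$$

By separating the values of $F_B/p_B$ at $2$ and at $n^{1/6}$, we see that

$$
\min(1,\theta/p_B)\le C\theta/b+C\ell^{-1}\log(F_B/p_B).
$$

By (3.2), the sum of these logarithms is at most $\Lambda+\log6d$. Hence $E\,\theta^N\le Z_\theta\exp\{C\theta(1+\max(\Lambda,0))\}$.

It remains to bound $\Lambda$. The term $d^{-2}$ in $A$ ensures that $1-\lambda_2\ge1/(3n)$, so $\Lambda\le\sum_{i\ge2}(\lambda_i+C\ell\lambda_i^2)$. Now $\sum_{i\ge2}\lambda_i=\operatorname{tr}(F^{-1}A)-1\le2\operatorname{tr}G$. Finally, $\sum_{i\ge2}\lambda_i^2$ is the squared distance from $F^{-1/2}AF^{-1/2}$ to the matrices of rank one. Subtracting a multiple of $U$ from $A$ shows that it is at most $4\|G-U\|^2$. □

We now build such a graph from $\sigma$ and $\tau$. Suppose that $\ell^{12}\le\theta\le\min(n,K)$, and put

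$$
\varepsilon=\ell^{-3},\qquad d=\lceil n/(\varepsilon a)\rceil,\qquad b=n/d,\qquad\eta=d^2/n.
$$

Then $b\le\varepsilon a$. If $d\ge2$, then $b\ge\varepsilon a/2$, and so

$$
\theta\eta\le4\ell^{-6},\qquad b/\theta\ge n^{1/3}. \tag{3.4}
$$

The $B$th *block* consists of the positions $s$ with $(B-1)b<s\le Bb$. Let $B_j$ and $B_j'$ be the blocks containing $\sigma(j)$ and $\tau(j)$. A *group* is the set of cards that $\sigma$ drops from one packet into one block. Let $r_j$ be the size of the group of card $j$. The card is *free* if $r_j=1$ and *tied* otherwise.

Let $\mathcal A$ be the event that every group has at most $\ell$ cards and every block receives at most $4\varepsilon b$ tied cards. Within a block, each position repeats an earlier packet number with conditional probability at most $\varepsilon$, and there are at most twice as many tied cards as repeats. A given position begins a group of more than $\ell$ cards with probability at most $\varepsilon^{\ell-1}$. Chernoff's bound therefore gives

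$$
P(\mathcal A^c)\le d\exp(-c\varepsilon b)+n\varepsilon^{\ell-1}\le n^{-2}.
$$

Define $d\times d$ matrices by

$$
T_{BB'}=\frac1b\#\{j:B_j'=B,\ B_j=B'\},\qquad
W_{BB'}=\frac2b\sum_{j\text{ tied}}r_j\mathbf 1(B_j'=B,\ B_j=B').
$$

Put $\Xi=\|T-U\|$ and $\Theta=\operatorname{tr}T+\operatorname{tr}W$.

We need two standard tools. The first is the Bernstein inequality in Hilbert space ([13], Theorem 3.3). If $X_1,\dots,X_n$ are martingale differences whose conditional $p$th absolute moments are at most $p!\,\Gamma^p$ for all $p\ge2$, then

$$
P\Big(\Big\|\sum X_j\Big\|>x\Big)\le2\exp\Big\{-c\min\Big(\frac{x^2}{n\Gamma^2},\frac x\Gamma\Big)\Big\}. \tag{3.5}
$$

The second is the Dvoretzky–Kiefer–Wolfowitz inequality [11]. For a sorted uniform sample it gives $P(\max_j|u_j-j/n|>x)\le2\exp(-2nx^2)$.

We also use the following observation. If $0\le M\le S$ entrywise and the entries of $M$ sum to at most $\delta d$, then $\|M\|^2\le\langle M,S\rangle\le\delta+\|M\|\,\|S-U\|$. Hence

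$$
\|M\|\le\sqrt\delta+\|S-U\|. \tag{3.6}
$$

LEMMA 3.2. *If $d\ge2$ and $1\le\lambda\le\ell^2\theta$, then $E\exp(\lambda\ell^3\Xi^2)$ and $E[\exp(\lambda\Theta);\mathcal A]$ are both at most $\exp(C\lambda)$.*

PROOF. Note that $\lambda\ell^3\eta\le4/\ell$ by (3.4). Let $v_j'$ be the fractional parts that define $\tau$. Let $\mathcal E$ be the event that $|v_{(s)}-s/n|$ and $|v'_{(s)}-s/n|$ are at most $\varepsilon/d$ for all $s$. It has probability at least $1/2$ and is independent of all packet numbers. It is therefore enough to bound the expectations on $\mathcal E$.

Divide the torus $(\mathbb R/\mathbb Z)^2$ into $d^2$ equal square cells. Let $\widetilde T$ be $1/b$ times the table counting the points $(v_j',v_j)$ in each cell. On $\mathcal E$, at most $C\varepsilon n$ cards are counted in different cells by $T$ and $\widetilde T$, and those cells are neighbors. By (3.6),

$$
\Xi\le C(\sqrt\varepsilon+\|\widetilde T-U\|).
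$$

The first assertion will follow if we show that

$$
P(\|\widetilde T-U\|>x)\le C\exp(-cx^2/\eta). \tag{3.7}
$$

For a signed measure on the torus, let $\|\cdot\|_d$ be the $L^2$ norm of its density after averaging over cells. A point mass has norm $d$, and $\|f\|_d\le\|f\|_2$ for functions. Writing $1$ for Lebesgue measure, we have $\|\widetilde T-U\|=n^{-1}\|\sum_j(\delta_{(v_j',v_j)}-1)\|_d$. Split the sum into two halves. By (1.3), each half may be replaced by a random walk $V_1,\dots,V_h$ on the torus, started at $V_0=0$. Its steps are $(a/n)(E_1,E_2)$, where $E_1,E_2$ are independent standard exponential variables.

Put $\alpha=2\pi a/n$, so that $1/\alpha\le d$. The step has Fourier coefficients $\psi=(1-\mathrm i\alpha m_1)^{-1}(1-\mathrm i\alpha m_2)^{-1}$. Let $g$ have mean zero and coefficients $\hat g=\psi/(1-\psi)$ at the nonzero frequencies. Then

$$
|\hat g|^2=\frac1{\alpha^2(m_1+m_2)^2+\alpha^4m_1^2m_2^2}.
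$$

Suppose $|m_1|=m\ge|m_2|$. If $|m_2|\le m/2$, the denominator is at least $\alpha^2m^2(1/4+\alpha^2m_2^2)$. Otherwise it is at least $\alpha^2(m_1+m_2)^2+\alpha^4m^4/4$. Summing over $m_2$ and using symmetry gives

$$
\sum_{\max(|m_1|,|m_2|)=m}|\hat g|^2\le C\Big(\frac1{\alpha^4m^4}+\frac d{\alpha^2m^2}\Big).
$$

Hence $\|g\|_2\le Cd^2$. Multiplying by $\min(1,\alpha^2m^2)$ before summing over $m$ shows that translation by one step changes $g$ by at most $Cd(1+E_1+E_2)$ in $L^2$.

Let $g_z$ be the translate of $g$ by $z$. Since $\psi(1+\hat g)=\hat g$, the measures

$$
X_j=\delta_{V_j}-1+g_{V_j}-g_{V_{j-1}}
$$

are martingale differences. They satisfy the hypothesis of (3.5) with $\Gamma=Cd$. Moreover $\sum(\delta_{V_j}-1)=\sum X_j+g_0-g_{V_h}$, and the last two terms have norm at most $Cn\eta\le Cn\sqrt\eta$. Only $x\le2d$ matters in (3.7), so (3.5) proves it.

For the second assertion, fix packet numbers for $\sigma$ in $\mathcal A$. Then $r_j\le\ell$ and $\sum r_j\le2n$. On $\mathcal E$,

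$$
\Theta\le\frac3b\sum_jr_j\chi_j,
$$

where $\chi_j$ indicates that $v_j'$ lies in a fixed arc of length $2/d$ determined by $B_j$. By the Cauchy–Schwarz inequality and (1.3), it suffices to bound $E\prod_{j\le h}(1+12\lambda r_j\chi_j/b)$ for the free walk.

A gamma density is unimodal, so for $j>i$ the conditional mean of $\chi_j$ given the first $i$ steps is at most $Cd^{-1}(1+d/\sqrt{j-i})$. For any interval $I$ of indices, the conditional mean of $\sum_{j\in I,\,j>i}12\lambda r_j\chi_j/b$ is thus at most

$$
\frac{C\lambda}n\sum_{j\in I}r_j+C\lambda\ell\eta.
$$

Divide the indices into at most $C\lambda$ intervals, on each of which this bound is at most $1/2$. Expand the product over one interval and condition successively, as in Khas'minskii's lemma. Given the past, the terms of degree $p$ have total mean at most $2^{-p}$. Each interval therefore contributes a factor of at most 2. □

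THEOREM 3.3. *Let $n$ be large, and let $\theta$ be an integer with $\log^{12}n\le\theta\le\min(n,K)$. Then $P(\mathcal A)\ge1-n^{-2}$, and*

$$
E[\theta^{\operatorname{cyc}\pi};\mathcal A]\le C^\theta Z_\theta,
$$

*where $\operatorname{cyc}\pi$ is the number of cycles of $\pi$.*

PROOF. Let $\mathcal F$ record $\tau$ and the number of times each packet number of $\sigma$ occurs in each block. It determines the $B_j$, the groups and $\mathcal A$. We work on $\mathcal A$. Given $\mathcal F$, the shuffle $\sigma$ is obtained by assigning the cards of each block to its positions by a uniform bijection, independently for different blocks, and then sorting each group. For distinct tied cards $j_1,\dots,j_p$, a union bound over the members of their groups gives

$$
P(\pi(j_i)=j_i'\text{ for all }i\mid\mathcal F)\le\prod_i\frac{2r_{j_i}}b\mathbf 1(B_{j_i}=B'_{j_i'}). \tag{3.8}
$$

The column sums of $W$ are at most $8\varepsilon\ell$, and its row sums are at most $4\ell$. Its operator norm is therefore at most $1/2$. Similarly, that of $T$ is at most 2. By (3.6), $\|W\|\le C\ell(\sqrt\varepsilon+\Xi)$.

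Let $Y$ be the number of cycles of $\pi$ that contain only tied cards. For $x\ge1$, expand $x^Y=(1+(x-1))^Y$ over sets of such cycles and apply (3.8). This gives

$$
E(x^Y\mid\mathcal F)\le\exp\Big(x\sum_{p\ge1}\frac{\operatorname{tr}W^p}p\Big)\le\exp\{x(\operatorname{tr}W+2\|W\|^2)\}. \tag{3.9}
$$

Now reveal $\pi$ on the tied cards. The cards outside these $Y$ cycles fall into paths $j_1\to\dots\to j_p$, in which only $j_p$ is free and $j_1$ is not the image of a tied card. Regard such a path as an edge from $B'_{j_1}$ to $B_{j_p}$, and let $bG$ be the table of these edges. The in-degree and out-degree of $B$ both equal the number of free cards in block $B$. The placement of the free cards matches the edges uniformly and independently at each vertex, and the resulting circuits are the remaining cycles of $\pi$.

If $d=1$, these cycles contribute a factor of at most $Z_\theta$. Also $W$ is a number at most $1/2$, so (3.9) finishes the proof. Assume from now on that $d\ge2$. By (3.4), Lemma 3.1 applies to $G$.

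Let $\bar G=E(G\mid\mathcal F)$. By (3.8), paths of length $p$ contribute at most $W^{p-1}T$ to $\bar G$, entrywise. A free card is the image of a tied card with probability at most $8\varepsilon\ell$. Hence, entrywise,

$$
T-W-8\varepsilon\ell\,T\le\bar G\le T+\sum_{p\ge1}W^pT.
$$

It follows that $\|\bar G-U\|\le C\ell(\sqrt\varepsilon+\Xi)$ and $\operatorname{tr}\bar G\le\operatorname{tr}T+2\|W\|(1+\Xi)$.

A transposition in one of the bijections changes $\pi$ on at most two groups. It alters only the paths that contain these cards or their images, so it changes $G$ by at most $8\ell/b$ in the sum of the absolute values of the entries. Reveal the bijections one value at a time. By Maurey's familiar transposition coupling, the increments of the resulting martingale obey the same bound. Put $R=\|G-\bar G\|+|\operatorname{tr}(G-\bar G)|$. Then (3.5) gives

$$
P(R>x\mid\mathcal F)\le4\exp\{-cx^2/(\ell^2\eta)\}. \tag{3.10}
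$$

Since $\ell^3\varepsilon=1$, Lemma 3.1 and the estimates for $\bar G$ yield

$$
E[\theta^{\operatorname{cyc}\pi};\mathcal A]\le Z_\theta\,E\big[\theta^Y\exp\{C\theta(1+\Theta+\ell^3\Xi^2+\ell R^2)\};\mathcal A\big].
$$

Apply Hölder's inequality with exponents $1+1/\log\theta$ and $1+\log\theta$. The first factor is a power of $E[(\mathrm e\theta)^Y;\mathcal A]$, and it is at most $C^\theta$ by (3.9) and Lemma 3.2. For the second factor, use (3.10), the Cauchy–Schwarz inequality and Lemma 3.2, with $\lambda=C\theta(1+\log\theta)\le\ell^2\theta$. It is at most $\exp\{C\lambda/(1+\log\theta)\}\le C^\theta$. □

**4. Typical decks.** We use standard facts about the symmetric group from [16], Chapter 7. For a partition $\mu$ of $n$, let $\chi^\mu$ be its character, $f^\mu$ its dimension and $s_\mu$ its Schur function. The Kostka number $\kappa_{\mu,\lambda}$ counts semistandard tableaux of shape $\mu$ and content $\lambda$. If $\lambda$ lists the multiplicities of the labels, a permutation $\pi$ fixes $\sum_\mu\kappa_{\mu,\lambda}\chi^\mu(\pi)$ decks in $\Omega$. Also

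$$
\theta^{\operatorname{cyc}\pi}=\sum_\mu s_\mu(1^\theta)\chi^\mu(\pi),\qquad s_{(n)}(1^\theta)=Z_\theta.
$$

The next lemma compares our deck either with a deck of marked cards or with a deck that has more labels.

LEMMA 4.1. *Let $\lambda$ have $k\ge2$ parts, and let $4k\le\theta\le t_0\le n/4$ be integers. Put $r=k+t_0$ and $t=n-\mu_1$. Then*

$$
\kappa_{\mu,\lambda}\le\kappa_{\mu,(n-r,1^r)}\quad\text{if }t\le t_0,\qquad
\kappa_{\mu,\lambda}\le\Big(\frac{C\theta}{t_0}\Big)^{\theta/2}\frac{s_\mu(1^\theta)}{Z_\theta}\quad\text{if }t>t_0.
$$

PROOF. We may assume that $\mu$ has at most $k$ rows. Let $\bar\mu$ be $\mu$ without its first row. A tableau of given content is determined by its lower rows, whose entries lie in $\{2,\dots,k\}$. Those rows are in turn determined by their content and their standardization. Therefore

$$
\kappa_{\mu,\lambda}\le s_{\bar\mu}(1^{k-1})\le\binom{t+k-2}tf^{\bar\mu}.
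$$

For $t\le t_0$ we have $n-r\ge\mu_2$, so $\kappa_{\mu,(n-r,1^r)}=\binom rtf^{\bar\mu}$. This proves the first inequality.

Put $q_j=s_\mu(1^j)/Z_j$. Weyl's dimension formula gives

$$
q_k=s_{\bar\mu}(1^{k-1})\prod_{j=2}^k\frac{\mu_1-\mu_j+j-1}{n+j-1},\qquad
\frac{q_j}{q_{j-1}}=\frac{\prod_{i\le k}(1+\mu_i/(j-i))}{1+n/(j-1)}\quad(j>k).
$$

The product in the first formula is at least $2^{-k}$ if $t\le n/4$. In all cases it is at least

$$
1/Z_k\ge(k/2\mathrm en)^k\ge(\theta/8\mathrm en)^{\theta/4}.
$$

Let $t'=\min(t,n/4)$. The parts of $\mu$ can be divided into two classes whose sums $x$ and $y$ are both at least $t'$. For $k<j\le\theta$, it follows that

$$
\frac{q_j}{q_{j-1}}\ge1+\frac{xy}{(j-1)(n+j-1)}\ge1+\frac{t'}{4\theta}.
$$

Thus $q_\theta\ge q_k(t'/4\theta)^{3\theta/4}$. In each of the cases $t_0<t\le n/4$ and $t>n/4$, this is at least $\kappa_{\mu,\lambda}(t_0/C\theta)^{\theta/2}$. □

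THEOREM 4.2. *For any $n$ cards with $k$ labels and any $a$,*

$$
\bar\Delta_a\le C(k+\log^{12}n)\sqrt n/a+C/n.
$$

PROOF. Put $\theta=4k+\lceil\log^{12}n\rceil$ and $t_0=C_1\theta$, where $C_1$ is a large absolute integer. Let $C_2$ be much larger than $C_1$. We may assume that $k\ge2$, that $n$ is large and that $K\ge C_2\theta$.

Suppose first that $n<C_2\theta$, so that $K>n$. It is enough to treat distinct cards, since forgetting labels cannot increase the distance. By [3], a permutation with $m$ descents has probability $f/n!$, where

$$
f=\prod_{i=0}^{n-1}\Big(1+\frac{i-m}a\Big).
$$

Then $1-f\le-\log f\le(n/a)|m-(n-1)/2|+n^3/a^2$. Under the uniform law, $m$ has mean $(n-1)/2$ and variance $(n+1)/12$. The distance is the uniform mean of $\max(1-f,0)$, so it is at most $2n/K\le C\theta/K$.

Now suppose $n\ge C_2\theta$. Then Theorems 2.2 and 3.3 and Lemma 4.1 all apply, with $r=k+t_0$. Let $Q$ be the law of $\sigma$ restricted to $\mathcal A$, and let $q\ge1-n^{-2}$ be its total mass. Put

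$$
h_\mu=\sum_{\sigma,\tau}Q(\sigma)Q(\tau)\chi^\mu(\tau^{-1}\sigma).
$$

This is the squared Hilbert–Schmidt norm of the Fourier transform of $Q$ at $\mu$. So $h_\mu\ge0$, and $h_{(n)}=q^2$.

Let $Q(D,D')$ be the $Q$-mass of the shuffles taking $D$ to $D'$. Two shuffles give the same result from $D$ exactly when $\tau^{-1}\sigma$ fixes $D$. Hence

$$
X:=\sum_{D,D'}\Big(Q(D,D')-\frac q{|\Omega|}\Big)^2=\sum_{\mu\ne(n)}\kappa_{\mu,\lambda}h_\mu.
$$

By the Cauchy–Schwarz inequality, $\bar\Delta_a\le1-q+\frac12\sqrt X$.

Split the sum according to Lemma 4.1. A permutation $\pi$ fixes $(\operatorname{fix}\pi)_r$ decks of content $(n-r,1^r)$. Both this count and $\theta^{\operatorname{cyc}\pi}$ are nonnegative, so removing a restriction to $\mathcal A$ can only increase their means. Therefore

$$
X\le E(\operatorname{fix}\pi)_r-q^2+\Big(\frac C{C_1}\Big)^{\theta/2}\frac{E[\theta^{\operatorname{cyc}\pi};\mathcal A]}{Z_\theta}
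\le\frac{Cr^2}{K^2}+\frac2{n^2}+\exp(-\theta),
$$

provided $C_1$ is large enough. The theorem follows. □

**5. Lower bounds.** The first bound holds for every dealing method. When $a$ is much smaller than $\sqrt n$, a card's final position is nearly determined by its original position modulo $n/a$. One Fourier coefficient of the deal then fluctuates too little.

THEOREM 5.1. *If no label occurs more than $2n/3$ times, then $\Delta_a^*(D')\ge1-CK^{1/3}$ for every $D'\in\Omega$.*

PROOF. We may assume that $K$ is small, which forces $n$ to be large. Divide the players into two teams, each receiving at least a third of the cards. Let $y_s$ be the indicator that position $s$ is dealt to the first team, minus the average of these indicators. Then $\sum y_s=0$, $|y_s|\le1$ and $\sum y_s^2\ge2n/9$. The deal determines the sequence $X_j=y_{\sigma(j)}$. Put

$$
S_i=n^{-1/2}\sum_{j\le i}X_j\,e(aj/n),\qquad M=\max_i|S_i|,\qquad F=\psi(M)\tanh(\operatorname{Re}S_n).
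$$

Here $\psi$ is 1 on $[0,H]$, is 0 on $[2H,\infty)$ and is linear in between, with $H=K^{-1/2}$.

Resample one packet number $L_s$, keeping $v_{(1)},\dots,v_{(n)}$ fixed. The entry $y_s$ moves from some index $j$ to some index $j'$, and the entries in between shift by one place. The partial sums therefore change as follows:

$$
|\text{change in }S_n|\le\frac{|e(aj'/n)-e(aj/n)|}{\sqrt n}+\frac{4\pi a}nM,\qquad
|\text{change in }M|\le\frac2{\sqrt n}+\frac{4\pi a}nM.
$$

By symmetry, $M$ on the right may be the smaller of its old and new values. If that exceeds $2H$, then $F$ does not change.

Let $u'$ be the sorted sample after resampling. Then $e(au_j)=e(v_{(s)})=e(au'_{j'})$. Since $E\max_i(u_i-i/n)^2\le C/n$, we obtain $E|e(aj'/n)-e(aj/n)|^2\le CK^2$. The Efron–Stein inequality now gives

$$
\operatorname{Var}F\le C(H^{-2}+H^2K^2)\le CK.
$$

So $F$ lies in a fixed interval $I$ of length $2K^{1/3}$, except with probability $CK^{1/3}$.

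For a uniform deal, $X$ is a uniform rearrangement of $y$. The conditional mean of $X_j$ given the earlier entries has $L^2$ norm at most $(n-j+1)^{-1/2}$. Subtracting these means and applying Doob's inequality gives $EM^2\le C$. Hence $P(M>H)\le CK$.

Bolthausen's theorem [4] states that if a matrix $(x_{ij})$ has zero row and column sums, and $\sum_ix_{i\sigma(i)}$ has variance 1 for uniform $\sigma$, then its distribution function is within $C\sum|x_{ij}|^3/n$ of the standard normal one. As $1\le a<n/2$, the variable $\operatorname{Re}S_n$ has mean 0 and variance in $[1/9,1]$. It is thus within $C/\sqrt n\le CK$ of a normal variable in this sense. The hyperbolic tangent of that normal variable has a bounded density. So a uniform deal has $F\in I$ with probability at most $CK^{1/3}$. □

When there are many labels, correlations between nearby cards remain visible for longer. To detect them we use the spectral gap of random transpositions [10]. For a function $f$ of a uniform permutation of $N$ objects, it gives

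$$
\operatorname{Var}f\le\frac1{2N}\sum_{i<j}E|f-f^{ij}|^2, \tag{5.1}
$$

where $f^{ij}$ is the value after $i$ and $j$ are transposed.

LEMMA 5.2. *If each of $k$ labels occurs $m=n/k$ times, then*

$$
1-\bar\Delta_a\le C(K^2/k^2+1/k+1/K^2).
$$

PROOF. We may assume $k\ge8$ and $K\ge1$. Let $D$ be uniform, and obtain $D'$ from it by a permutation $\sigma$. Then $\bar\Delta_a$ is the distance between the laws of $(D,D')$ when $\sigma$ is an $a$-shuffle and when $\sigma$ is uniform. The distance is unchanged if we also observe the independent sample $v_{(1)},\dots,v_{(n)}$. Put $z_j=e(v_{(\sigma(j))})$. For each label $x$, the sum

$$
Z(x)=\sum_{D(j)=x}z_j=\sum_{D'(s)=x}e(v_{(s)})
$$

is observed. In both cases $D$ is independent of $z$. For an $a$-shuffle $z_j=e(au_j)$, while for uniform $\sigma$ the $z_j$ are independent and uniform on the circle.

Put

$$
\alpha=2\pi a/n,\quad\phi=(1-\mathrm i\alpha)^{-1},\quad\beta=\min(1,1/\alpha),\quad g=\lceil\alpha^{-2}\rceil,\quad q=\lfloor n/4g\rfloor.
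$$

Then $n/8\le qg\le n/4$. Divide the first $2gq$ positions into $q$ segments of length $2g$. Let $h_{ij}=(|\phi|/\phi)^{j-i}$ if $i$ is in the first half and $j$ in the second half of the same segment, and let $h_{ij}=0$ otherwise. The matrix $h$ has operator norm $g$ and squared Hilbert–Schmidt norm $qg^2$.

Split the labels into two classes of sizes $\lfloor k/2\rfloor$ and $\lceil k/2\rceil$. Let $I_1$ and $I_2$ be the positions of $D$ occupied by the two classes. Let $\zeta_j$ be $Z(D(j))$ minus the average of $Z$ over the class of $D(j)$. Our statistic $Y$ and its unobserved counterpart $Y_0$ are

$$
Y=\sum_{i\in I_1,\,j\in I_2}h_{ij}\bar\zeta_i\zeta_j,\qquad
Y_0=\sum_{i\in I_1,\,j\in I_2}h_{ij}\bar z_iz_j.
$$

We first compare them. Condition on $z$ and $I_1$. The labelings of $I_1$ and $I_2$ are then independent. With $N=|I_1|$ and $w_1$ the average of $z$ over $I_1$,

$$
E\zeta_i=\frac{N-m}{N-1}(z_i-w_1)\qquad(i\in I_1),
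$$

and the fraction lies in $[1/2,1]$. We claim that for any fixed vector $y$,

$$
\operatorname{Var}\sum_{i\in I_1}y_i\zeta_i\le Cm\|y\|^2. \tag{5.2}
$$

We may center $y$ and $z$ on $I_1$. The sum then equals $\sum_xy(x)Z(x)$, where $y(x)=\sum_{D(i)=x}y_i$. Transposing different labels $x=D(i)$ and $x'=D(j)$ changes it by

$$
(y_j-y_i)(Z(x)-Z(x'))+(z_j-z_i)(y(x)-y(x'))+2(y_j-y_i)(z_j-z_i).
$$

The variance formula for sampling without replacement gives $E|Z(D(i))|^2\le Cm$ and $E|y(D(i))|^2\le C(|y_i|^2+m\|y\|^2/N)$. So (5.1) implies (5.2). The same statements hold for $I_2$, with average $w_2$.

By (5.2) and independence, the conditional variance of $Y$ is at most $C(m^2qg^2+mng^2)$. Its conditional mean differs from $\gamma Y_0$ by at most $Cng(|w_1|+|w_2|)$, where $\gamma\in[1/4,1]$ is deterministic. Each $w_i$ is distributed as an average of at least $n/3$ independent uniform points of the circle. In both cases, therefore,

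$$
E|Y-\gamma Y_0|^2\le Cg^2(m^2q+mn). \tag{5.3}
$$

The variable $Y_0$ involves only the first half of the deck. By (1.3), up to a constant factor in probabilities, we may replace the $u_j$ by the free walk. Given $I_1$, the segments then make independent contributions of modulus at most $g^2$, so the variance of $Y_0$ is at most $qg^4$. This is also true for uniform $\sigma$, and in that case the mean is zero.

For the free walk, $E\,h_{ij}\bar z_iz_j=|\phi|^{j-i}\ge c\beta$ whenever $h_{ij}\ne0$. The number of such pairs in $I_1\times I_2$ has mean at least $2qg^2/9$. By (5.1), its variance is at most $Cng^2$. Except with probability $C/n$, the conditional mean of $Y_0$ is therefore at least $c\beta ng$.

Test whether $\operatorname{Re}Y$ exceeds a sufficiently small multiple of $\beta ng$. By (5.3) and Chebyshev's inequality, the two error probabilities sum to at most

$$
\frac Cn+C\,\frac{m^2q+mn+qg^2}{\beta^2n^2}.
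$$

If $\alpha\le1$, then $\beta=1$, $q\le CK^2$ and $g\le n/K^2$. If $\alpha>1$, then $g=1$ and $\beta^{-2}=4\pi^2K^2/n$. Either way we obtain the stated bound. □

THEOREM 5.3. *If $k\ge2$ and each of $k$ labels occurs $n/k$ times, then*

$$
\bar\Delta_a\ge1-C\big(a/(k\sqrt n)\big)^{1/6}.
$$

PROOF. Put $\delta=K/k$, and assume $\delta<1$. If $k\le\delta^{-1/2}$, then $K\le\delta^{1/2}$, and Theorem 5.1 gives the result. Otherwise choose a multiple $a'$ of $a$ with

$$
\delta^{1/4}k\le a'/\sqrt n\le2\delta^{1/4}k.
$$

Further shuffling cannot increase the distance, so $\bar\Delta_a\ge\bar\Delta_{a'}$. By Lemma 5.2, $\bar\Delta_{a'}\ge1-C\delta^{1/2}$. □

**6. Card games.** Take $a=2^t$ and apply Markov's inequality to Theorems 4.2 and 5.3. This gives the cutoff described at the outset.

COROLLARY 6.1. *For each $\delta>0$ there is a constant $s$ with the following property. Let $n$ be sufficiently large, let $k\ge2$ divide $n$, and let each of $k$ labels occur $n/k$ times. For all but a fraction $\delta$ of starting decks, the total variation distance after $t$ riffle shuffles is*

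$$
\begin{aligned}
&\text{greater than }1-\delta&&\text{if }t\le\tfrac12\log_2n+\log_2k-s,\\
&\text{less than }\delta&&\text{if }t\ge\tfrac12\log_2n+\log_2(k+\log^{12}n)+s.
\end{aligned}
$$

*The same holds for all but a fraction $\delta$ of the methods of dealing $k$ equal hands.*

The cutoff time can be written as $\frac32\log_2n-\log_2m$, where $m$ is the number of copies of each card or the size of a hand. Each doubling of $m$ thus saves one shuffle. For a fixed number of labels, as in blackjack or a red and black deck, a typical starting order needs asymptotically one third as many shuffles as a deck of distinct cards. The constants in our proofs are large, and for 52 cards the computations in [8] remain the better guide.

Conger and Howald [6] asked how much the method of dealing matters and whether cyclic dealing is best. For a fixed number of players, Theorem 5.1 and Corollary 6.1 give the optimal number of shuffles. Every method needs at least $\frac12\log_2n-O(1)$, and almost every method needs at most $\frac12\log_2n+O(\log\log n)$.

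Our upper bound concerns almost all decks and does not single out any particular one. We expect that the term $\log^{12}n$ can be removed, which would give a bounded window for small $k$ as well, but we have not proved this.
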